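\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\title{The phase transition for random triangle-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nib}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\maketitle

\begin{abstract}
The random graph $G_{n,p}$ with $p=c/\sqrt n$ has comparable numbers of edges and triangles. For every $c>0$ we determine the logarithmic asymptotics of the probability that it is triangle-free, and its typical structure on this event. There is a single phase transition, at an explicit constant $c_*\approx 4.341$, where the proportion of edges in the largest cut jumps from $1/2$ to more than $0.9999$. The proof gives a variational formula for lower tails throughout the critical window, for every strictly $2$-balanced graph containing a cycle and for a general class of hypergraphs. This formula is attained by a weighted version of the random greedy process. For triangles we solve the variational problem exactly.
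\end{abstract}

\section{Introduction}

Triangle-free graphs with about $n^{3/2}$ edges have a special place in probabilistic combinatorics, as this is the density at which a typical edge of a random graph begins to lie in a triangle. There are two natural ways to choose such a graph at random. One is the triangle-free process, in which $G(i+1)$ is formed from $G(i)$ by adding a uniformly random pair that completes no triangle. Following Bohman \cite{B}, it was shown by Bohman and Keevash \cite{BK} and by Fiz Pontiveros, Griffiths and Morris \cite{FGM} that this process resembles a random graph until it has $(\frac1{2\sqrt2}+o(1))n^{3/2}\sqrt{\log n}$ edges. They deduced the Ramsey bound $R(3,t)\ge(\frac14-o(1))t^2/\log t$. The constant has since been raised to $1/3$ in \cite{CJMS} and to $1/2$ in \cite{HHKP}, while Shearer's upper bound \cite{Sh} has constant $1$.

The other way is to condition $G_{n,p}$ on being triangle-free. Here the behaviour is known on either side of the critical density. For $p\ll n^{-1/2}$, Janson, {\L}uczak and Ruci\'nski \cite{JLR} showed that the Poisson approximation gives the logarithm of the probability of having no triangle. For $p\gg n^{-1/2}$, a theorem of {\L}uczak \cite{Lu} shows that the conditioned graph is almost bipartite. The container method \cite{BMS,ST} extends this to other forbidden graphs, and Kozma and Samotij \cite{KS} reduced lower tails in this denser range to a variational problem.

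The window $p=c/\sqrt n$ lies between the ranges of these methods. Jenssen, Perkins and Potukuchi \cite{JPP} determined the logarithmic asymptotics for $c<e^{-1/2}$, and showed that a phase transition must occur for some larger $c$. With Simkin \cite{JPPS} they extended their formula to a class of hypergraphs, below a uniqueness threshold for the hard-core model. In this paper we treat the whole window, and locate the transition.

To state the answer we define two functions. For $c>0$ let $a$ be the solution of $ae^{a^2}=c$, and put
\[ F_0(c)=a/2+a^3/3. \]
We will see that $C(u)=\sqrt u\,\exp(u\coth^2u)/\sinh u$ first decreases and then increases on $(0,\infty)$. For $c\ge c_0:=\min C$ let $u$ be the largest solution of $C(u)=c$, and put
\[ y=\sqrt u\coth u,\qquad r=\tanh u,\qquad F_1(c)=y/2+y^3(1-r^3)/3. \]
We will also see that there is a unique $c_*>c_0$ with $F_0(c_*)=F_1(c_*)$.

\begin{theo}\label{prob}
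For fixed $c>0$ and $p=c/\sqrt n$,
\[ \lim_{n\to\infty} n^{-3/2}\log\P(G_{n,p}\text{ is triangle-free})
=\begin{cases}F_0(c)-c/2&\text{if }c\le c_*,\\ F_1(c)-c/2&\text{if }c\ge c_*.\end{cases} \]
\end{theo}

The two cases correspond to different structures. Write $e(X,Y)$ for the number of adjacent pairs in $X\times Y$.

\begin{theo}\label{structure}
Let $G$ be $G_{n,c/\sqrt n}$ conditioned to be triangle-free. The following hold with high probability.
\begin{enumerate}[(i)]
\item If $c<c_*$ then $e(X,Y)=an^{-1/2}|X||Y|+o(n^{3/2})$ for all vertex sets $X,Y$.
\item If $c>c_*$ then there is a balanced bipartition of the vertices such that $e(X,Y)=y(1\pm r)n^{-1/2}|X||Y|+o(n^{3/2})$, with the plus sign when $X$ and $Y$ lie in different parts and the minus sign when they lie in the same part.
\end{enumerate}
\end{theo}

Solving the defining equations numerically gives $c_*\approx4.341$, at which point $a\approx1.152$, $y\approx2.167$ and $r\approx0.99983$. Thus at the transition the number of edges almost doubles, and the proportion of them in the largest cut jumps from $1/2$ to $(1+r)/2>0.9999$.

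These results are suggested by the following heuristic. We may first pay an entropy cost to change the edge probabilities, and then pay the Poisson cost of avoiding the triangles expected with the new probabilities. We show that optimising this strategy gives the correct answer in much greater generality. Recall that a graph $H$ is \emph{strictly $2$-balanced} if $m_2=(e_H-1)/(v_H-2)$ exceeds the same ratio for every proper subgraph on at least three vertices. A \emph{kernel} is a bounded symmetric measurable function on $[0,1]^2$, and $t(H,W)$ is the homomorphism density of $H$ in a kernel $W$. Write
\[ \varphi(u)=u\log u-u+1,\qquad \Lambda_x(y)=y\,\varphi(\min\{1,x/y\}),\qquad \Lambda_x(0)=0. \]
In particular $\Lambda_0(y)=y$.

\begin{theo}\label{subgraphs}
Let $H$ be a strictly $2$-balanced graph with $k$ edges that contains a cycle. Fix $c>0$ and $\eta\in[0,1)$, let $p=cn^{-1/m_2}$, and let $X$ count copies of $H$ in $G_{n,p}$. Then
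\[ \lim_{n\to\infty}\frac{-\log\P(X\le\eta\E X)}{n^{2-1/m_2}}
=\min_{0\le W\le c}\left\{\frac c2\int\varphi(W/c)+\frac{\Lambda_{\eta c^k}(t(H,W))}{|\mathrm{Aut}(H)|}\right\}. \]
Conditional on $X\le\eta\E X$, the cut distance from $n^{1/m_2}G_{n,p}$ to the set of minimisers tends to zero in probability.
\end{theo}

If $H$ satisfies Sidorenko's inequality $t(H,W)\ge(\int W)^k$, as even cycles and complete bipartite graphs do, then Jensen's inequality shows that every minimiser is constant. So for these graphs the formula is a minimum over one real variable, for every $c$.

We can also compare the two models with which we began. Let $t_*\approx0.576$ be half the value of $a$ at $c=c_*$. The next result says that up to time $t_*$ the triangle-free process is as widely spread as the uniform distribution, on the exponential scale.

\begin{theo}\label{process}
Fix $0<t\le t_*$ and let $m=\lfloor tn^{3/2}\rfloor$. The number of triangle-free graphs on $[n]$ with $m$ edges is
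\[ \binom{\binom n2}{m}\exp\left(-\left(\tfrac43t^3+o(1)\right)n^{3/2}\right). \]
Any family containing $G(m)$ with probability at least $1/2$ contains an $e^{-o(m)}$ proportion of them.
\end{theo}

Our results concern counting and typical structure; they do not improve the bounds on $R(3,t)$. In the next section we state our main technical result, for hypergraphs, and outline its proof. The two bounds in that result are proved in Sections \ref{sec:upper} and \ref{sec:lower}, and we deduce Theorem \ref{subgraphs} in Section \ref{sec:graphs}. In Section \ref{sec:tri} we solve the variational problem for triangles and prove the other three theorems. Section \ref{sec:conclude} contains some open problems.

\section{Overview}

\subsection{The main technical result}

Fix $k\ge2$, and let $\mc H$ be a $k$-uniform hypergraph on a set $V$ of size $N$. The \emph{link} of a vertex $v$ is $L_v=\{e\sm\{v\}:v\in e\in\mc H\}$. Let $\Delta_j$ be the maximum number of edges containing a given $j$-set. Let $X(S)$ be the number of edges inside $S\sub V$, and let $V_p$ contain each vertex independently with probability $p$. Asymptotic notation refers to a sequence of pairs $(\mc H,p)$.

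\begin{defn}
We call $(\mc H,p)$ \emph{critical} if $p\to0$, $Np\to\infty$, and for some constant $K\ge1$,
\[ \Delta_1\le Kp^{1-k},\qquad \Delta_j=o(p^{j-k})\ \ (2\le j<k),\qquad \max_{u\ne v}|L_u\cap L_v|=o(p^{1-k}). \]
\end{defn}

These are qualitative versions of the conditions used by Bennett and Bohman \cite{BB} to analyse the random greedy process; we do not assume regularity. For $w\in[0,p]^V$ write
\[ w^S=\prod_{v\in S}w_v,\qquad e(w)=\sum_{e\in\mc H}w^e,\qquad h_v=\sum_{T\in L_v}w^T. \]
Then $h_v\le K$ and $\sum_vw_vh_v=ke(w)$, so $e(w)\le KNp$. Put $i(\rho)=p\,\varphi(\rho/p)$ and
\[ \Phi_x(w)=\sum_v i(w_v)+\Lambda_x(e(w)). \]

\begin{theo}\label{main}
If $(\mc H,p)$ is critical then, uniformly for $x\ge0$,
\[ -\log\P(X(V_p)\le x)=\min_{w\in[0,p]^V}\Phi_x(w)+o(Np). \]
\end{theo}

\subsection{Strategy}

Suppose for this outline that $x=0$, and let $I$ be $V_p$ conditioned to be independent. We reveal $I$ in a random order. A vertex is \emph{closed} once some member of its link is known to lie in $I$, and a closed vertex contributes no entropy. Thus an upper bound on the entropy follows if vertices are closed as often as the Poisson approximation predicts.

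We achieve this by first conditioning on a small random sample of the coordinates. This device is known as pinning (see \cite{CKPZ}), and Kozma and Samotij \cite{KS} used it to make the vertices of a typical edge nearly independent above the critical density. In the window this is impossible, as $I$ contains no edge. Our main observation is that we need independence only on unions of members of a link. There are of order $N$ such configurations in $V_p$, far more than the order $Np$ of the number of edges, and this is enough for pinning to succeed.

For the lower bound we run a greedy process in which the rate at each vertex is raised to compensate for its chance of being closed. For the variational problem, we reweight vertices to show that an optimal kernel has only one positive eigenvalue. The Schur product theorem then determines the signs of the odd terms in the power series of its entropy.

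\subsection{Some calculations and further notation}

We write `whp' for `with probability $1-o(1)$', and $(Y)_j=Y(Y-1)\cdots(Y-j+1)$. For an integer $Y\ge0$ and $\zeta\in[0,1]$, Taylor's theorem shows that
\begin{equation}\label{taylor}
\sum_{j=0}^M\frac{(Y)_j}{j!}(\zeta-1)^j\quad\text{is at least $\zeta^Y$ for even $M$, and at most $\zeta^Y$ for odd $M$.}
\end{equation}
We will also use
\begin{equation}\label{dual}
\Lambda_x(y)=\sup_{0<\zeta\le1}\{x\log\zeta+(1-\zeta)y\},\qquad i(\rho)\ge\rho\log(\pi/p)-\pi+p\quad(\pi>0).
\end{equation}
The relative entropy of a Bernoulli variable of mean $\rho$ with respect to one of mean $p$ is at least $i(\rho)$. If $\rho=O(p)$ then it equals $i(\rho)+O(p^2)$.

The next lemma collects the consequences of criticality.

\begin{lemma}\label{count}
The following hold uniformly for $v,v'\in V$ and $U\sub V$ of bounded size.
\begin{enumerate}[(i)]
\item $\sum_{T\in L_v}p^{|T\sm U|}=O(1)$.
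\item The terms of this sum with $0<|T\cap U|<k-1$ contribute $o(1)$.
\item The sum of $p^{|T\cup T'|}$ over intersecting $T\in L_v$ and $T'\in L_{v'}$ with $(v,T)\ne(v',T')$ is $o(1)$.
\item Only $o(p^{1-k})$ sets $T\in L_v$ meet $U$. If $v\notin U$ then only $o(p^{1-k})$ of the others are such that $U\cup T$ contains an edge not contained in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
The terms with $|T\cap U|=j$ contribute $O(\Delta_{j+1}p^{k-1-j})$, and $\Delta_k\le1$. This gives (i) and (ii). These imply (iii) for $T\ne T'$, and the condition on $|L_v\cap L_{v'}|$ covers $T=T'$.

The first part of (iv) holds as $\Delta_2=O(p^{2-k})$. For the second, suppose that the new edge has $j$ vertices in $U$, so that $1\le j<k$. If $j=1$ then $T\in L_u\cap L_v$ for some $u\in U$. Otherwise there are $O(\Delta_j)$ choices for the edge and then at most $\Delta_{k-j+1}$ choices for $T$. In either case there are $o(p^{1-k})$ possibilities.
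\end{proof}

\section{Upper bound}\label{sec:upper}

Let $I$ be $V_p$ conditioned on $X(V_p)\le x$. As this event is decreasing, the conditional probability that $v\in I$, given the status of any other vertices, is at most $p$. The upper bound on the probability in Theorem \ref{main} is a consequence of the following lemma.

\begin{lemma}\label{upper}
For every $\eps\in(0,1)$ there is $\tau>0$ such that the following holds for large $N$ and some $\theta\in[\tau,\eps]$. Let $A$ be a copy of $V_\theta$ independent of $I$, let $\mc F$ be generated by $A$ and $I\cap A$, and put $w_v=\P(v\in I\sm A\mid\mc F)$. Then
\[ \E\Phi_x(w)\le-\log\P(X(V_p)\le x)+2\eps Np. \]
\end{lemma}

Give the vertices independent uniform times $t_v\in[0,1]$, independently of $I$. Let $\rho_v(t)\le p$ be the conditional probability that $v\in I$, given the set of vertices $u\ne v$ with $t_u<t$ and the status of each of them. This is a martingale in $t$. Hence $\Psi(t)=\sum_v\E\rho_v(t)^2$ is non-decreasing, with values in $[0,Np^2]$.

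Let $Q$ be a large integer constant and $\tau=\eps/(Q+1)$. By the pigeonhole principle we can choose $\theta\in\{\tau,2\tau,\dots,Q\tau\}$ with
\begin{equation}\label{pin}
\Psi(\theta+\tau)-\Psi(\theta)\le Np^2/Q.
\end{equation}
Let $A=\{v:t_v<\theta\}$ and $B=\{v:\theta\le t_v<\theta+\tau\}$. Then $w_v=\rho_v(\theta)$ for $v\notin A$, and $w_v=0$ for $v\in A$.

\subsection{Independence on stars}

A \emph{$j$-star} with centre $v$ is a sequence $T_1,\dots,T_j$ of pairwise disjoint members of $L_v$, called its \emph{petals}. Its \emph{body} is the union of its petals, which has size $b=j(k-1)$. Define
\[ \eta_{v,j}=\sum\left|\P(S\sub I\sm A\mid\mc F)-w^S\right|, \]
where the sum is over $j$-stars with centre $v$, and $S$ denotes the body.

\begin{lemma}\label{stars}
For fixed $j\ge1$ we have $\E\sum_v\eta_{v,j}\le(jkK^jQ^{-1/4}+o(1))N$.
\end{lemma}

\begin{proof}
Generate $I$ in order of time, using independent uniform variables $\xi_v\in[0,1]$: we put $v\in I$ if $\xi_v\le\rho_v(t_v)$. Define
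\[ J=\{v\in B:\xi_v\le w_v\},\qquad R=\{v\in B:\xi_v\le p\},\qquad D=J\triangle(I\cap B). \]
Then $R$ is distributed as $V_{\tau p}$ and contains both $J$ and $I\cap B$. By \eqref{pin}, orthogonality of martingale increments and Cauchy--Schwarz,
\begin{equation}\label{disagree}
\E|D|=\sum_v\int_\theta^{\theta+\tau}\E|\rho_v(t)-\rho_v(\theta)|\,dt\le\tau NpQ^{-1/2}.
\end{equation}
Let $S$ have size $b$. Given $\mc F$, the probabilities of $S\sub I\cap B$ and $S\sub J$ are respectively $\P(S\sub I\sm A\mid\mc F)$ and $w^S$, each multiplied by $(\tau/(1-\theta))^b$. If exactly one of these two events occurs then $S\sub R$ and $S$ meets $D$. So, writing $Z_u$ for the number of $j$-stars (with any centre) whose body satisfies $u\in S\sub R$,
\begin{equation}\label{eta}
\E\sum_v\eta_{v,j}\le\tau^{-b}\,\E\sum_{u\in D}Z_u\le\tau^{-b}\Big(\E|D|\sum_u\E Z_u^2\Big)^{1/2}.
\end{equation}

We claim that
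\begin{equation}\label{second}
\E Z_u^2\le\left((jkK^j)^2\tau^{2b-1}+o(1)\right)/p.
\end{equation}
The left side is the sum of $(\tau p)^{|S\cup S'|}$ over pairs of stars whose bodies contain $u$. There are at most $jk\Delta_1^j\le jkK^jp^{-b}$ such stars, so the pairs with $S\cap S'=\{u\}$ contribute at most the main term.

For the other pairs we show $\sum p^{|S\cup S'|}=o(1/p)$. Call the centres $v,v'$, and assume that $u$ lies in the first petals $T_1,T'_1$. We sum over the petals one at a time, with a factor $p$ for each new vertex. The choice of $(v,T_1)$ contributes $O(1)$. Once the centres are known, each further petal contributes $O(1)$ by Lemma \ref{count}(i).

If $|T_1\cap T'_1|=\ell\ge2$ then the choice of $(v',T'_1)$ contributes $O(\Delta_\ell p^{k-1-\ell})=o(1/p)$. If $T_1\cap T'_1=\{u\}$ and $v=v'$ then it contributes at most $\Delta_2p^{k-2}=O(1)$. Otherwise it contributes $O(1/p)$, and we need one more saving. A later petal avoids $u$ and the first petal of its own star, so it has at most $k-2$ vertices in $T_1\cup T'_1$. If some later petal meets this set, we sum over it next and gain a factor $o(1)$ by Lemma \ref{count}(ii). If none does, then two later petals intersect, and we gain $o(1)$ by Lemma \ref{count}(iii). This proves \eqref{second}. The lemma follows on substituting \eqref{disagree} and \eqref{second} in \eqref{eta}.
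\end{proof}

\subsection{The entropy estimate}

\nib{Proof of Lemma \ref{upper}.}
The relative entropy of $I$ with respect to $V_p$ is $-\log\P(X(V_p)\le x)$. Writing $\rho_v=\rho_v(t_v)$, the chain rule gives
\begin{equation}\label{chain}
-\log\P(X(V_p)\le x)\ge\E\sum_{v\notin A}i(\rho_v).
\end{equation}
For $v\notin A$, let $Y_v$ count the sets $T\in L_v$ with $T\sub I\sm A$ whose vertices all precede $v$. Put $s_v=(t_v-\theta)/(1-\theta)$ and $\lambda_v=s_v^{k-1}h_v$. Let $\E'$ denote expectation conditional on $\mc F$ and $t_v$.

In the expansion of $\E'(Y_v)_j$, a star with body $S$ contributes $s_v^{b}\P(S\sub I\sm A\mid\mc F)$, and the intersecting sequences contribute $o(1)$ by Lemma \ref{count}(i,iii). In the expansion of $\lambda_v^j$, the same star contributes $s_v^bw^S$, and the intersecting sequences contribute $o(1)$ by Lemma \ref{count}(iv). Thus $|\E'(Y_v)_j-\lambda_v^j|\le\eta_{v,j}+o(1)$. By \eqref{taylor}, for fixed even $M$ and all $\zeta\in(0,1]$,
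\[ \E'\zeta^{Y_v}\le e^{-(1-\zeta)\lambda_v}+\gamma_v,\quad\text{where}\quad \gamma_v=\frac{K^{M+1}}{(M+1)!}+\sum_{j=1}^M\eta_{v,j}+o(1). \]
By Lemma \ref{stars} we can choose $M$ and then $Q$ so that $e^K\E\sum_v\gamma_v\le\eps N$.

Now apply \eqref{dual} with $\pi=w_v\zeta^{Y_v}e^{(1-\zeta)\lambda_v}$. Since $\E'\rho_v=w_v$ and $\E'[\rho_vY_v]=\E'[1_{v\in I}Y_v]$, we obtain
\[ \E'i(\rho_v)\ge i(w_v)+(1-\zeta)w_v\lambda_v+\E'[1_{v\in I}Y_v]\log\zeta-pe^K\gamma_v. \]
(This also holds if $w_v=0$, as then $\rho_v=0$.) We average over $s_v$, which is uniform on $[0,1]$, and sum over $v\notin A$. As $\sum_{v\notin A}1_{v\in I}Y_v=X(I\sm A)\le x$, this gives
\[ \E\Big[\sum_{v\notin A}i(\rho_v)\Bigm|\mc F\Big]\ge\sum_{v\notin A}i(w_v)+(1-\zeta)e(w)+x\log\zeta-pe^K\sum_v\gamma_v. \]
By \eqref{dual}, the supremum of the right side over $\zeta$ is $\Phi_x(w)-p|A|-pe^K\sum_v\gamma_v$. Taking expectations and using \eqref{chain} completes the proof. \qed

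\section{Lower bound}\label{sec:lower}

Fix $\eps\in(0,1/2K)$ and a large integer $Q$. Given $w\in[0,p]^V$, let $\zeta=\max\{\eps,\min\{1,x/e(w)\}\}$, taking $\zeta=1$ if $e(w)=0$. Then
\begin{equation}\label{zeta}
\zeta e(w)\le x+K\eps Np\qquad\text{and}\qquad\varphi(\zeta)e(w)\le\Lambda_x(e(w)).
\end{equation}

\subsection{The compensated process}

Assign to each vertex an independent uniform \emph{round} $\ell_v\in\{0,\dots,Q-1\}$. We build a set $J$ round by round. Let $Y_v$ count the sets $T\in L_v$ whose vertices all joined $J$ before round $\ell_v$. In its round, each vertex $v$ independently joins $J$ with probability
\[ \pi_v=w_v\zeta^{Y_v}e^{(1-\zeta)\lambda_v},\quad\text{where}\quad\lambda_v=(\ell_v/Q)^{k-1}h_v. \]
We implement this by the test $\xi_v\le\pi_v$, for independent uniform $\xi_v\in[0,1]$. Then $J\sub R:=\{v:\xi_v\le e^Kp\}$. Let $X^*(S)$ count the edges in $S$ in which one vertex has a strictly later round than all the others.

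\begin{lemma}\label{marginals}
Uniformly for sets $S$ of bounded size, conditional on the rounds of the vertices of $S$,
\[ \P(S\sub J)=\zeta^{X^*(S)}w^S+o(p^{|S|}). \]
\end{lemma}

\begin{proof}
First note that the rounds of vertices outside $R$ do not affect $J$. So conditioning on the rounds of boundedly many further vertices changes $\P(S\sub J)$ by only $O(p^{|S|+1})$.

We use induction on the latest round $\ell$ occurring in $S$, the case $\ell=0$ being clear. Let $S_1$ consist of the vertices of $S$ in round $\ell$, and let $S_0=S\sm S_1$ and $\lambda=\sum_{v\in S_1}\lambda_v$. When $S_0\sub J$ we have $\sum_{v\in S_1}Y_v=X^*(S)-X^*(S_0)+Y$. Here $Y$ counts the pairs $(v,T)$ with $v\in S_1$, $T\in L_v$ and $T\not\sub S_0$ such that all of $T$ joined $J$ before round $\ell$. Therefore
\begin{equation}\label{step}
\P(S\sub J)=w^{S_1}e^{(1-\zeta)\lambda}\zeta^{X^*(S)-X^*(S_0)}\,\E[1_{S_0\sub J}\,\zeta^Y].
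\end{equation}

Expand $\E[1_{S_0\sub J}(Y)_j]$ as a sum over sequences of $j$ distinct pairs $(v_i,T_i)$. Call a sequence \emph{generic} if $S,T_1,\dots,T_j$ are pairwise disjoint and every edge in $S_0\cup\bigcup T_i$ lies in $S_0$. As $J\sub R$, the other sequences contribute $o(p^{|S_0|})$. Indeed, those meeting $S_1$ contribute nothing. For the rest we apply Lemma \ref{count}(ii) to a set meeting $S_0$, or else (iii) to two intersecting sets, or else (iv) to the set that completes a new edge, and we apply (i) to all other sets.

By induction, a generic sequence contributes
\[ (\ell/Q)^{j(k-1)}\zeta^{X^*(S_0)}w^{S_0}\prod_iw^{T_i}+o(p^{|S_0|+j(k-1)}). \]
There are $O(p^{-j(k-1)})$ sequences, allowing repetition, and by Lemma \ref{count}(iv) all but $o(p^{-j(k-1)})$ are generic. Hence $\E[1_{S_0\sub J}(Y)_j]=\zeta^{X^*(S_0)}w^{S_0}\lambda^j+o(p^{|S_0|})$ for each fixed $j$. As $\lambda=O(1)$, the bounds \eqref{taylor} give
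\[ \E[1_{S_0\sub J}\,\zeta^Y]=\zeta^{X^*(S_0)}w^{S_0}e^{-(1-\zeta)\lambda}+o(p^{|S_0|}). \]
Substituting in \eqref{step} completes the induction.
\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{main}}

A given edge has two vertices in the same round with probability at most $k^2/Q$. So by Lemma \ref{marginals}, both $\E X(J)$ and $\E X^*(J)$ are within $(k^2K/Q+o(1))Np$ of $\zeta e(w)$.

We also have $\mathrm{Var}\,X(J)=o(N^2p^2)$. Indeed, by Lemma \ref{marginals}, two disjoint edges whose union contains no other edge have covariance $o(p^{2k})$. Intersecting pairs contribute $O(Np)$ by Lemma \ref{count}(i). Each edge is in only $O(\sum_{j=1}^{k-1}\Delta_j\Delta_{k-j})=O(p^{-k})$ of the remaining pairs, so these also contribute $O(Np)$. Thus for large $Q$, by \eqref{zeta} whp $J$ belongs to
\[ \mc E=\{S\sub V:X(S)\le x+2K\eps Np\}. \]

Let $\mc D$ be the relative entropy of $J$ with respect to $V_p$. By convexity and the chain rule, $\mc D\le\sum_v\E i(\pi_v)+O(Np^2)$, where
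\[ i(\pi_v)=\pi_v\big(\log(w_v/p)-1+(1-\zeta)\lambda_v+Y_v\log\zeta\big)+p. \]
Lemma \ref{marginals} gives $\E[\pi_v\mid\ell_v]=w_v+o(p)$. The error here is also $O(w_v)$, so it is still $o(p)$ after multiplication by $\log(w_v/p)$. Furthermore, $\E\lambda_v\le h_v/k$ and $\sum_v\E[\pi_vY_v]=\E X^*(J)$. Hence, if $Q$ is large in terms of $\eps$,
\[ \mc D\le\sum_vi(w_v)+(1-\zeta+\zeta\log\zeta)e(w)+\eps Np\le\Phi_x(w)+\eps Np. \]
By the data processing inequality, $\P(J\in\mc E)\log(1/\P(V_p\in\mc E))\le\mc D+\log2$. Since $\Phi_x(w)=O(Np)$, we deduce that $-\log\P(V_p\in\mc E)\le\Phi_x(w)+2\eps Np$.

Finally, from any set in $\mc E$ we can delete at most $d=\lceil2K\eps Np\rceil$ vertices to leave at most $x$ edges. Therefore
\[ \P(V_p\in\mc E)\le\P(X(V_p)\le x)\sum_{j\le d}\binom Nj(2p)^j\le\P(X(V_p)\le x)\,(2eNp/d)^d. \]
As $\eps$ and $w$ are arbitrary, this proves the lower bound. Together with Lemma \ref{upper} it proves Theorem \ref{main}. \qed

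\section{Subgraph counts}\label{sec:graphs}

We use the following standard facts (see \cite{Lo,CV}). Kernels with values in $[0,c]$ form a compact space under the cut distance. On this space $t(H,W)$ is continuous, and $\int\chi(W)$ is lower semicontinuous for any continuous convex $\chi$. If a sequence of weighted graphs with weights in $[0,c]$ and order tending to infinity converges to $W$, then it can be labelled so as to converge to $W$ in the cut norm. For a function $f$ on pairs of vertices we write $\|f\|_\square=\max_{X,Y}|\sum_{i\in X,j\in Y}f(ij)|$.

\nib{Proof of Theorem \ref{subgraphs}.}
Let $V=E(K_n)$, and let $\mc H$ consist of the edge sets of copies of $H$. The assumptions imply that $m_2>1$ and that $H$ has minimum degree at least $2$. We have $p^{1-k}=\Theta(n^{v_H-2})$ and $\Delta_1=O(n^{v_H-2})$. A subgraph of $H$ with $2\le j<k$ edges and $\ell$ non-isolated vertices has $\ell-2>(j-1)/m_2$, so it lies in $O(n^{v_H-\ell})=o(p^{j-k})$ copies. A member of $L_u\cap L_v$ covers every vertex of $u\cup v$, so $|L_u\cap L_v|=O(n^{v_H-3})$. Thus $(\mc H,p)$ is critical, and $Np/n\to\infty$.

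Let $x=\eta\E X$. For $w\in[0,p]^V$, let $W$ be the step kernel of the weighted graph $n^{1/m_2}w$. Then $\Phi_x(w)/n^{2-1/m_2}$ differs from the expression in braces in the theorem by $o(1)$, uniformly in $w$. Conversely, every kernel with values in $[0,c]$ is an $L^1$ limit of such step kernels. So the formula follows from Theorem \ref{main}, and the minimum is attained by compactness.

For the last statement, take $w$ as in Lemma \ref{upper}. Given $I$, the set $I\cap A$ is a $\theta$-random subset of $I$. Hoeffding's inequality and a union bound over the $4^n$ pairs $(X,Y)$ give
\[ \E\|1_I-\theta^{-1}1_{I\cap A}\|_\square=O(\tau^{-1}\sqrt{nNp})=o(Np). \]
By Jensen's inequality the same holds with $1_I$ replaced by $\E[1_I\mid\mc F]=w+1_{I\cap A}$. Hence $\E\|1_I-w\|_\square\le(\eps+o(1))Np$. Also $\E[\Phi_x(w)-\min\Phi_x]\le(2\eps+o(1))Np$, by Lemma \ref{upper} and Theorem \ref{main}. Let $\eps$ tend to zero slowly. By Markov's inequality, whp $\|1_I-w\|_\square=o(Np)$ and the step kernel of $w$ is within $o(1)$ of attaining the minimum. By compactness and semicontinuity, this kernel is at cut distance $o(1)$ from a minimiser. \qed

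\section{The variational problem for triangles}\label{sec:tri}

Fix $c>0$ and write $\sigma(u)=u(1+\log(c/u))$. For $H=K_3$ and $\eta=0$, the expression in Theorem \ref{subgraphs} is $c/2-F(W)$, where
\[ F(W)=\frac12\int\sigma(W)-\frac16t(K_3,W). \]
Truncating $W$ at $c$ does not decrease $F$, so it is equivalent to maximise $F$ over all non-negative kernels.

For $y>0$ and $0\le r\le1$, let $W_{y,r}$ take the value $y(1+r)$ between the two halves of $[0,1]$ and $y(1-r)$ within them. Put
\[ f(r)=\frac{\varphi(1+r)+\varphi(1-r)}2=\sum_{j\ge2\text{ even}}\frac{r^j}{j(j-1)}. \]
Then $f'(r)=\mathrm{artanh}\,r$ and
\begin{equation}\label{block}
2F(W_{y,r})=\sigma(y)-yf(r)-y^3(1-r^3)/3.
\end{equation}

\begin{theo}\label{solve}
Up to relabelling, every maximiser of $F$ has the form $W_{y,r}$.
\end{theo}

Until this is proved we fix a maximiser $W$, with $0\le W\le c$. We regard kernels as operators on $L^2[0,1]$, but products and powers of kernels are pointwise except inside a trace. We ignore null sets. Write
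\[ d(x)=\int W(x,x')\,dx',\qquad\bar d=\int d,\qquad T=t(K_3,W). \]

\subsection{Optimality conditions}

The following lemma uses an infinitesimal form of Zykov's symmetrisation \cite{Z}.

\begin{lemma}\label{opt}
We can write $W=z-P$ with $z(x,x')=b\,g(x)g(x')$, where $0<b\le c$ and
\begin{enumerate}[(i)]
\item $g$ is positive and bounded away from zero, $\int g=1$, $\int g^2\le2$ and $g\le4$;
\item $P$ is positive semidefinite, $Pg=0$ and $|P|\le z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U(x,x')=\int W(x,s)W(s,x')\,ds$. As $\sigma'(0+)=\infty$ we have $W>0$, and varying $W$ gives $W=ce^{-U}$. In particular $W\ge ce^{-c^2}$ and $\sigma(W)=W+WU$.

For bounded $h$ with $\int h=0$, replace the measure $dx$ by $(1+\eps h(x))dx$. The result is equivalent to a kernel on $[0,1]$, so $F$ does not increase. Writing $T(x)=\int W(x,x')U(x,x')\,dx'$, the change in $F$ is
\[ \eps\int h(x)\left(d(x)+\tfrac12T(x)\right)dx+\tfrac12\eps^2\ip h{Wh}+O(\eps^3). \]
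We deduce that $d(x)+T(x)/2$ is constant, so that $d(x)\le\bar d+T/2$, and that
\begin{equation}\label{negative}
\ip h{Wh}\le0\quad\text{whenever}\quad\textstyle\int h=0.
\end{equation}

By Jensen's inequality, $T=\int W\log(c/W)\le\bar d\log(c/\bar d)$. Thus
\[ c/4=F(W_{c/2,1})\le F(W)=\bar d/2+T/3\le\bar d\left(\tfrac12+\tfrac13\log(c/\bar d)\right). \]
The right side increases with $\bar d\le c$, and $\frac12+\frac13\log4<1$. So $\bar d>c/4$, whence $T\le2\bar d$ and $d(x)\le2\bar d$.

By \eqref{negative}, $W$ has exactly one positive eigenvalue $\lambda$, and $\bar d\le\lambda\le c$. Its non-negative unit eigenfunction $\psi$ is bounded away from zero, as $W$ is. Let $\bar\psi=\int\psi$. Taking $h=\psi-\bar\psi$ in \eqref{negative} gives $\lambda-2\lambda\bar\psi^2+\bar\psi^2\bar d\le0$, so $\bar\psi^2\ge1/2$. By Cauchy--Schwarz, $\lambda^2\psi(x)^2\le c\,d(x)$, so $\psi^2\le2c/\bar d<8$. Therefore (i) holds with $g=\psi/\bar\psi$ and $b=\lambda\bar\psi^2$.

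Now $P=z-W$ is positive semidefinite, and $Pg=0$. The kernel $R=P/z$ is also positive semidefinite, and $R\le1$ as $W\ge0$. If $R_{AB}$ denotes its average on $A\times B$, then $R_{AA}+2R_{AB}+R_{BB}\ge0$, so $R_{AB}\ge-1$. Hence $|R|\le1$.
\end{proof}

\subsection{Removing the odd terms}

We keep the notation $R=P/z$. We measure the irregularity of $W$ by $D=\int g\log g$, which is non-negative and vanishes only if $g=1$.

\begin{lemma}\label{odd}
$\int\sigma(W)\le\int\big(\sigma(z)-zf(R)\big)+0.93\,bD$.
\end{lemma}

\begin{proof}
We have the identity
\[ \sigma(z(1-R))=\sigma(z)-zf(R)-\sum_{j\ge3\text{ odd}}\frac{zR^j}{j(j-1)}+P\log(z/c). \]
Each $R^j$ is positive semidefinite, by the Schur product theorem applied to step function averages of $R$. So $\int zR^j=b\ip g{R^jg}\ge0$, and it remains to bound the integral of the last term.

Let $q=g-1-\log g\ge0$. Using $b\le c$, then $Pg=0$, and then $\ip{2+q}{P(2+q)}\ge0$, we have
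\[ \int P\log(z/c)\le2\ip{\log g}{P1}=-2\ip1{P1}-2\ip q{P1}\le\tfrac12\ip q{Pq}. \]
As $P\le z$, this is at most $\frac b2(\int gq)^2=\frac b2(v-D)^2$, where $v=\int(g-1)^2\le1$ and $v-D=\int gq\ge0$. The function
\[ \frac{\varphi(u)}{(u-1)^2}=\int_0^1\frac{1-s}{1+s(u-1)}\,ds \]
is decreasing, and exceeds $0.28$ at $u=4$. So $D=\int\varphi(g)\ge0.28v$. Thus $\frac12(v-D)^2\le\frac12(0.72)^2v\le0.93D$.
\end{proof}

\subsection{A concavity estimate}

For $\kappa\ge\mu\ge0$ and $y>0$ define
\[ G_\kappa(y)=\sigma(y)-\tfrac12\kappa y^2+\max_{0\le r\le1}\left\{\tfrac12\mu y^2r^2-yf(r)\right\}. \]
The maximum is attained at a unique point $r(y)$, which depends continuously on $y$. It is $0$ if $\mu y\le1$, and otherwise it is the positive solution of $r=\tanh(\mu yr)$. Thus $G_\kappa$ is continuously differentiable, with
\begin{equation}\label{deriv}
G_\kappa'(y)=\log(c/y)-f(r)+\mu yr^2-\kappa y,\quad\text{where } r=r(y).
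\end{equation}

\begin{lemma}\label{concave}
The function $G_\kappa$ is strictly concave. It has a maximum at some $y_0>0$, and $G_\kappa(y)\le G_\kappa(y_0)-\frac12y_0\varphi(y/y_0)$ for all $y>0$.
\end{lemma}

\begin{proof}
It suffices to show that $yG_\kappa''(y)\le-1/2$ when $\mu y\ne1$, as the statements then follow by integration. This is clear if $\mu y<1$. Otherwise write $r=\tanh u$, so that $\mu y=u\coth u$. Put $\gamma=u/\sinh u$ and $\beta=\gamma/\cosh u=\mu y(1-r^2)$. Differentiating gives $\mu y^2rr'=u^2/((1-\beta)\cosh^2u)$. Since $\kappa\ge\mu$ and $\beta^2+u^2/\cosh^2u=\gamma^2$,
\[ yG_\kappa''=-1-\kappa y+\mu yr^2+\mu y^2rr'\le-1-\beta+\frac{u^2}{(1-\beta)\cosh^2u}=-\frac{1-\gamma^2}{1-\beta}. \]
It remains to show that $1+\beta\ge2\gamma^2$. The derivative of $\sinh u\,(\cosh u)^{-1/3}$ is $\frac23(\cosh u)^{2/3}+\frac13(\cosh u)^{-4/3}$, which increases from $1$. Therefore
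\begin{equation}\label{hyperbolic}
\frac{\sinh^3u}{u^3\cosh u}\quad\text{increases from $1$ on }(0,\infty).
\end{equation}
In particular $\beta\ge\gamma^4$, so $1+\beta\ge2\sqrt\beta\ge2\gamma^2$.
\end{proof}

\subsection{Proof of Theorem \ref{solve}}

Let $\mu^2=\int P^2=\int z^2R^2$, and note that the positive eigenvalue of $W$ satisfies $\lambda^2=\int z^2$. We have
\begin{equation}\label{trace}
T=\lambda^3-\mathrm{tr}(P^3)\ge\lambda^3-\mu^3.
\end{equation}
Take any $\kappa\ge\mu$. Then $\mu^3/3=\frac\mu2\int z^2R^2-\mu^3/6$, and $\lambda^3/3\ge\frac\kappa2\int z^2-\kappa^3/6$ by the AM--GM inequality. So Lemma \ref{odd} gives
\begin{equation}\label{pointwise}
2F(W)\le\int G_\kappa(z)+(\kappa^3-\mu^3)/6+0.93\,bD.
\end{equation}
We now apply Lemma \ref{concave}. As $\int y_0\varphi(z/y_0)=2bD+y_0\varphi(b/y_0)\ge2bD$, we obtain
\begin{equation}\label{final}
2F(W)\le G_\kappa(y_0)+(\kappa^3-\mu^3)/6-0.07\,bD.
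\end{equation}

We claim that $\kappa$ can be chosen so that $G_\kappa(y_0)+(\kappa^3-\mu^3)/6\le2F(W_{y_0,r})$, where $r=r(y_0)$. Suppose first that $G_\kappa'(\kappa)=0$ for some positive $\kappa\ge\mu$. For this choice $y_0=\kappa$, and the claim follows from \eqref{block} and the inequality $\mu(y_0r)^2/2-\mu^3/6\le(y_0r)^3/3$.

Now suppose that there is no such $\kappa$. By \eqref{deriv}, $G_\kappa'(\kappa)$ is continuous and tends to $-\infty$ as $\kappa\to\infty$. If $\mu=0$ it also tends to $+\infty$ as $\kappa\to0$. So we must have $\mu>0$ and $G_\mu'(\mu)<0$. Taking $\kappa=\mu$ gives $y_0<\mu$, and so
\[ G_\mu(y_0)\le\sigma(y_0)-y_0f(r)-y_0^3(1-r^2)/2. \]
The claim again follows from \eqref{block}, as $3(1-r^2)-2(1-r^3)=(1-r)^2(1+2r)\ge0$.

Since $W$ is a maximiser, the claim and \eqref{final} show that $D=0$ and that equality holds throughout. Thus $g=1$ and $z=b$. Equality in \eqref{trace} means that $P$ has rank at most one, and equality in \eqref{pointwise} means that $|R|$ is the constant $r(b)$. As $P1=0$, it follows that $W$ is a relabelling of $W_{b,r(b)}$. \qed

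\subsection{Locating the transition}

\nib{Proof of Theorems \ref{prob} and \ref{structure}.}
By Theorems \ref{subgraphs} and \ref{solve}, it remains to maximise \eqref{block}. This is strictly concave in $y$, so for each $r$ there is a unique optimal $y$, given by
\begin{equation}\label{besty}
\log(c/y)=f(r)+y^2(1-r^3).
\end{equation}
The resulting value of $F$ is $M(r)=y/2+y^3(1-r^3)/3$. At $r=0$ we have $y=a$ and $M(0)=F_0(c)$.

For $0<r<1$ we have $2M'(r)=y(y^2r^2-\mathrm{artanh}\,r)$, which is negative near both endpoints, as $y\le c$. Write $r=\tanh u$, so that $f(r)=ur-\log\cosh u$. Then $M'(r)=0$ exactly when $y=\sqrt u\coth u$ solves \eqref{besty}. This is the condition
\begin{equation}\label{cu}
c=ye^{y^2}/\cosh u=C(u).
\end{equation}
Differentiating, we find
\[ 2u\frac{C'(u)}{C(u)}=1-\frac{u^3\cosh u}{\sinh^3u}\cdot\frac{4u-1+e^{-2u}}{u^2}. \]
The first fraction on the right decreases by \eqref{hyperbolic}. The second equals $2/u+4\int_0^1(1-s)e^{-2us}ds$, so it decreases from $\infty$ to $0$. Thus $C$ first decreases and then increases, as claimed in the introduction, and it tends to infinity at both ends.

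Consequently $M$ is strictly decreasing if $c\le c_0$; in particular $F_1(c_0)<F_0(c_0)$. If $c>c_0$ then $M$ has two interior critical points. Only the larger can be a maximum, and its value is $F_1(c)$.

The derivatives of $F_0$ and $F_1$ with respect to $\log c$ are $a/2$ and $y/2$, as these are stationary values of $F(W_{y,r})$. By \eqref{cu}, $ye^{y^2}>c=ae^{a^2}$, so $F_1-F_0$ is strictly increasing. It is eventually positive, because $\max F\ge c/4$ whereas $F_0(c)=O(\log^{3/2}c)$. So it has a unique zero $c_*$. Up to relabelling, the only maximiser is the constant $a$ for $c<c_*$, and is $W_{y,r}$ for $c>c_*$. Both theorems now follow from Theorem \ref{subgraphs}, using the labelling fact from Section \ref{sec:graphs} for the weighted graph $w$ in its proof. \qed

\nib{Proof of Theorem \ref{process}.}
Let $N=\binom n2$, $a=2t$ and $c=ae^{a^2}\le c_*$, and put $p=c/\sqrt n$. Each graph with $m$ edges has probability $p^m(1-p)^{N-m}$ in $G_{n,p}$. So by Theorem \ref{prob} the logarithm of the number of triangle-free ones is at most
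\[ (F_0(c)+o(1))n^{3/2}+m\log(\sqrt n/c)=\log\binom Nm-\left(\tfrac43t^3+o(1)\right)n^{3/2}. \]

On the other hand, by \cite{B,BK}, whp at every step $i\le m$ the triangle-free process has $(1+o(1))e^{-4i^2/n^3}N$ available pairs. The probability that this holds and that $G(m)$ is a given graph is at most
\[ m!\prod_{i<m}\frac{(1+o(1))e^{4i^2/n^3}}N\le\binom Nm^{-1}\exp\left(\left(\tfrac43t^3+o(1)\right)n^{3/2}\right). \]
This gives a matching lower bound on the size of any family containing $G(m)$ with probability at least $1/2$, which proves both statements. \qed

\section{Concluding remarks}\label{sec:conclude}

As the number of edges jumps at $c_*$, conditioning $G_{n,p}$ does not describe uniformly random triangle-free graphs with $tn^{3/2}$ edges when $t$ lies between about $0.576$ and $1.084$. We conjecture that the kernels $W_{2t,r}$ remain optimal when the number of edges is fixed. This would extend Theorem \ref{process} up to the time given by $4t^2=3\min_rf(r)/r^3$, that is, $t\approx0.710$. Our proof does not give this, because with the additional constraint we obtain \eqref{negative} only on a subspace of codimension two.

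It would also be interesting to solve the variational problem for larger cliques, where we expect a transition to an almost multipartite structure. Finally, one would like to count pseudorandom triangle-free graphs when $t$ has order $\sqrt{\log n}$, which is the range relevant to $R(3,t)$. The expression in Theorem \ref{process} is largest at $t\sim\frac1{2\sqrt2}\sqrt{\log n}$. This is exactly the time at which the triangle-free process terminates, which suggests that the process stops at the density where such graphs are most numerous.

\begin{thebibliography}{99}

\bibitem{BMS} J. Balogh, R. Morris and W. Samotij, Independent sets in hypergraphs, {\em J. Amer. Math. Soc.} 28 (2015).

\bibitem{BB} P. Bennett and T. Bohman, A note on the random greedy independent set algorithm, {\em Random Structures Algorithms} 49 (2016).

\bibitem{B} T. Bohman, The triangle-free process, {\em Adv. Math.} 221 (2009).

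\bibitem{BK} T. Bohman and P. Keevash, Dynamic concentration of the triangle-free process, {\em Random Structures Algorithms} 58 (2021).

\bibitem{CJMS} M. Campos, M. Jenssen, M. Michelen and J. Sahasrabudhe, A new lower bound for the Ramsey numbers $R(3,k)$, arXiv:2505.13371.

\bibitem{CV} S. Chatterjee and S. R. S. Varadhan, The large deviation principle for the Erd\H{o}s--R\'enyi random graph, {\em European J. Combin.} 32 (2011).

\bibitem{CKPZ} A. Coja-Oghlan, F. Krzakala, W. Perkins and L. Zdeborov\'a, Information-theoretic thresholds from the cavity method, {\em Adv. Math.} 333 (2018).

\bibitem{FGM} G. Fiz Pontiveros, S. Griffiths and R. Morris, The triangle-free process and the Ramsey number $R(3,k)$, {\em Mem. Amer. Math. Soc.} 263 (2020).

\bibitem{HHKP} Z. Hefty, P. Horn, D. King and F. Pfender, Improving $R(3,k)$ in just two bites, arXiv:2510.19718.

\bibitem{JLR} S. Janson, T. {\L}uczak and A. Ruci\'nski, An exponential bound for the probability of nonexistence of a specified subgraph in a random graph, in {\em Random Graphs '87}, Wiley, 1990.

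\bibitem{JPP} M. Jenssen, W. Perkins and A. Potukuchi, Lower tails for triangles inside the critical window, preprint, 2024.

\bibitem{JPPS} M. Jenssen, W. Perkins, A. Potukuchi and M. Simkin, Non-existence probabilities and lower tails in the critical regime via Belief Propagation, preprint, 2026.

\bibitem{KS} G. Kozma and W. Samotij, Lower tails via relative entropy, {\em Ann. Probab.} 51 (2023).

\bibitem{Lo} L. Lov\'asz, {\em Large Networks and Graph Limits}, American Mathematical Society, 2012.

\bibitem{Lu} T. {\L}uczak, On triangle-free random graphs, {\em Random Structures Algorithms} 16 (2000).

\bibitem{ST} D. Saxton and A. Thomason, Hypergraph containers, {\em Invent. Math.} 201 (2015).

\bibitem{Sh} J. B. Shearer, A note on the independence number of triangle-free graphs, {\em Discrete Math.} 46 (1983).

\bibitem{Z} A. A. Zykov, On some properties of linear complexes, {\em Mat. Sbornik} 24 (1949).

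\end{thebibliography}

\end{document}
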